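\documentclass[11pt]{article}
\usepackage{a4}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\def\<{\langle}
\def\>{\rangle}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\rk{\operatorname{rank}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remar}{Remark}
\newcommand{\pr}{\noindent {\it Proof.\quad}}

\begin{document}

\title{On the linearity of even Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finitely generated even Artin group is linear over $\C$, in a degree that depends only on the number of generators. In particular, these groups are residually finite.
\end{abstract}

\section{Introduction}

A group is {\it linear over $\C$} if it embeds in some GL$_n(\C)$. An {\it Artin group} has a finite generating set $S$ and, for each pair $s\neq t$ in $S$, a label $m_{st}\in\{2,3,\ldots,\infty\}$. Each finite label gives a relation $sts\cdots=tst\cdots$ with $m_{st}$ letters on each side. Whether all Artin groups are linear, or even residually finite, is a well-known open problem. Linearity is known for right-angled Artin groups \cite{humphries}, for braid groups \cite{bigelow,krammer}, and more generally in spherical type \cite{cw,digne}.

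An Artin group is {\it even} if all its finite labels are even. Such a group is known to be residually finite if it is of FC type \cite{bmp}, or if no four generators have pairwise finite labels \cite{js}. It is known to be Hopfian if no label equals $2$ \cite{ms}. See \cite{elm} for a recent account of the residual properties of this class. As far as we know, residual finiteness has remained open for even Artin groups in general. Our main result (Corollary \ref{main}) is that all of them are linear over $\C$.

Our construction is loosely related to an idea of Metaftsis, Raptis and Varsos \cite[Theorem 3.1]{mrv}. To embed an HNN-extension in a linear group, they first realize its relations by an automorphism of the base group. They then multiply the stable letters by a free letter which centralizes the base, and injectivity follows by a length argument. We do something analogous, simultaneously for all the relations of an Artin group. Each relation is realized by $2\times2$ matrices, and is then conjugated by free letters which commute with the data it shares with the other relations. The length that survives is the number of times a word can pass from one relation to another. Reading a length from the degree in an indeterminate goes back to Nisnevi\v c \cite{nisnevich} and Shalen \cite{shalen}; see \cite{wise} for a recent use.

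The free letters must in the end be replaced by matrices, and matrices satisfy polynomial identities. This is dealt with by a side result (Proposition \ref{width}): a non-zero product of matrices of linear forms, however long, is not an identity of $N\times N$ matrices, where $N$ depends only on the size of the factors. The last section lists some consequences of the main result.

We expect the theorem to extend to Artin groups with no label equal to $3$. We do not prove this, and we obtain nothing about odd labels or about linearity over $\Z$.

\section{On products of matrices of linear forms}

Throughout the paper vectors are rows, unless stated otherwise, and matrices and groups act on the right.

Let $L_1,\ldots,L_d$ be matrices with at most $W$ rows and columns, whose product is defined, and whose entries are linear forms over $\C$ in finitely many non-commuting variables. Such products are the algebraic branching programs of Nisan \cite{nisan}. In this section we bound, in terms of $W$ alone, the size of the matrices needed to detect that the product is non-zero. The argument combines two known ideas. One is to raise the rank by passing to larger matrices, as in \cite{iqs}. The other is that a product of invertible factors needs to be perturbed in only a few places, as in \cite{agks}.

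For an interval $I=[a,b]$ of integers, $0\le a\le b\le d$, put $P_I=L_{a+1}\cdots L_b$, the identity if $a=b$. Let $N r_N(I)$ be the largest rank of $P_I(X)$, where $X$ is a tuple of complex $N\times N$ matrices. By Amitsur's theorem \cite[Section 3.2]{rowen}, generic $N\times N$ matrices lie in a division subring of the matrix ring over the field generated by their entries. Gaussian elimination over this subring shows that $r_N(I)$ is an integer. Direct sums show that $r_N(I)\le r_{NN'}(I)$.

Put $r(I)=\max_N r_N(I)\le W$, and call $I$ {\it $N$-exact} if $r_N(I)=r(I)$. An $N$-exact interval is $NN'$-exact. If $P_I\neq0$ then $r(I)\ge1$, since no non-zero polynomial vanishes on matrices of all sizes.

Fix $N$, and a tuple $X^0$ of size $N$ at which every $P_I$ has its largest rank. The maps $L_k(X^0):E_{k-1}\to E_k$ form a representation of a linearly oriented quiver, which is a direct sum of interval representations \cite{gabriel}. So there is a finite family of intervals, called {\it bars}, such that $E_k$ has as basis the bars containing $k$, and $L_k(X^0)$ keeps the bars containing $[k-1,k]$ and kills the others. Let $E$ be the space with basis all the bars. Let $\pi_I$ be the coordinate projection onto the bars containing $I$, and put $\pi_k=\pi_{[k,k]}$. These projections commute and have rank at most $NW$. Moreover $\pi_a\pi_b=\pi_{[a,b]}=P_{[a,b]}(X^0)$.

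A {\it move at the place $k$} is a map $\psi=L_k(X)$ with $X$ of size $N$, regarded as an endomorphism $\psi=\pi_{k-1}\psi\pi_k$ of $E$. A sequence of $c\ge 1$ moves $\psi_1,\ldots,\psi_c$, at places $k_1,\ldots,k_c$ in $(a,b]$, has the {\it $I$-value}
$$(\pi_a-\pi_I)\,\psi_1\Gamma\psi_2\Gamma\cdots\Gamma\psi_c\,(\pi_b-\pi_I).$$
Here the factor $\Gamma$ between a move at $k$ and a following move at $k'$ is $1-\pi_I$ if $k<k'$, and is $-\pi_I$ if $k\ge k'$.

\begin{lemma}\label{values}
If all $I$-values vanish, then $I$ is $N$-exact. If some sequence of $c$ moves has non-zero $I$-value, then $r_{N(c+1)}(I)>r_N(I)$.
\end{lemma}

\pr Tensor everything with $\C^{N'}$, and perturb each $L_k(X^0)$ by a sum $\Psi_k$ of moves at $k$ tensored with $N'\times N'$ matrices. The product over $I$ becomes $\pi_I+\Phi$, where $\Phi$ is the sum of all $\pi_a\Psi_{k_1}\cdots\Psi_{k_i}\pi_b$ with $a<k_1<\cdots<k_i\le b$. Suppose that the $\Psi_k$ are small, or strictly upper triangular in the second tensor factor. Then the rank of $\pi_I+\Phi$ is $NN'r_N(I)$ plus the rank of the Schur complement
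$$\Sigma=(\pi_a-\pi_I)(\Phi-\Phi\pi_I\Phi+\Phi\pi_I\Phi\pi_I\Phi-\cdots)(\pi_b-\pi_I).$$
On expanding, $\Sigma$ is the sum of the $I$-values of $\Psi_{k_1},\ldots,\Psi_{k_i}$ over all sequences of places, increasing or not.

If all $I$-values vanish, then $\Sigma=0$ for all tuples near $X^0\otimes1$. So $r_{N'}(I)\le r_{NN'}(I)=r_N(I)$ for every $N'$.

Now suppose that $L_{k_1}(X_1),\ldots,L_{k_c}(X_c)$ has non-zero $I$-value. Take $N'=c+1$, matrix units $e_{ij}$ with $0\le i,j\le c$, an invertible matrix $Z={\rm diag}(z_0,\ldots,z_c)$, and
$$X=\Bigl(X^0\otimes1+\sum_{j=1}^cX_j\otimes e_{j-1,j}\Bigr)(1\otimes Z).$$
Moving all the factors $Z$ to the right shows that $P_I(X)Z^{a-b}$ is the perturbed product with
$$\Psi_k=\sum_j\omega_j^{k-a-1}L_k(X_j)\otimes e_{j-1,j},\qquad \omega_j=z_{j-1}/z_j.$$
The $(0,c)$ block of $\Sigma$ is a polynomial in $\omega_1,\ldots,\omega_c$, and the given $I$-value is its coefficient at $\prod_j\omega_j^{k_j-a-1}$. So $\Sigma\neq0$ for a suitable $Z$. \qed

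\begin{lemma}\label{short}
There is a function $c(\cdot)$ with the following property. Suppose that every subinterval of $[a+1,b-1]$ is $N$-exact and that $I=[a,b]$ is not. Then some sequence of at most $c(NW)$ moves has non-zero $I$-value.
\end{lemma}

\pr Put $n=NW$. By Lemma \ref{values} there is a sequence with non-zero $I$-value. Take a shortest one, $\psi_1,\ldots,\psi_c$, at places $k_1,\ldots,k_c$. Multiply all $I$-values by a fixed row on the left and a fixed column on the right, chosen so that this one becomes a non-zero scalar. Every proper subsequence has value $0$.

The {\it left vector} of a sequence is the part of its value ending with its last move. Let $p_j$ be the left vector of $\psi_1,\ldots,\psi_j$, and let $q_j$ be the column formed by the part of the value beginning with $\psi_j$. Thus $p_j\Gamma q_{j+1}\ne0$. By the Erd\H os--Szekeres theorem, it is enough to bound the lengths of the non-increasing and of the strictly increasing subsequences of $(k_j)$.

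Suppose that $k_{j_1}\ge\cdots\ge k_{j_{n+2}}$ with $j_1<\cdots<j_{n+2}$. For $i\le n+1$ let $m_i$ be the least $j\ge j_i$ with $k_{j+1}\le k_{j_i}$. Then $m_i<j_{i+1}$ and $k_{m_i}\ge k_{j_i}\ge k_{m_i+1}$. For $i\le i'$ we get $k_{m_i}\ge k_{m_{i'}+1}$, so $-p_{m_i}\pi_Iq_{m_{i'}+1}$ is the value of a subsequence. It is non-zero for $i=i'$ and zero for $i<i'$. This gives an invertible triangular matrix of size $n+1$, contrary to $\rk\pi_I\le n$.

Suppose now that there is a strictly increasing subsequence which is very long in terms of $n$. By Ramsey's theorem it contains terms $t_i=k_{j_i}$, $0\le i\le 2n+3$, such that the projections $\pi_{[t_i,t_{i'}-1]}$, $i<i'$, all have the same rank. They are then all equal to $\Pi=\pi_{[t_0,t_{2n+3}-1]}$. Put $\Lambda=\Pi-\pi_I$, a projection of rank at most $n$. If $\psi,\psi'$ are moves at $k\le t_{i-1}$ and $k'\ge t_i$, then $\pi_k\pi_{k'-1}=\pi_k\pi_{k'-1}\Pi$, and so
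\begin{equation}\label{jump}
\psi\Gamma\psi'=\psi\Lambda\psi'.
\end{equation}

For $i\ge1$, let $y_i$ be the first index after $j_{i-1}$ with $k_{y_i}\ge t_i$, and let $x_i$ be the last index before $y_i$ with $k_{x_i}\le t_{i-1}$. Then $j_{i-1}\le x_i<y_i\le j_i$, and the moves strictly between $x_i$ and $y_i$ have places strictly between $t_{i-1}$ and $t_i$.

Let $\mathcal U_i$ be spanned by the vectors $p\Lambda$, where $p$ is the left vector of a subsequence of $\psi_1,\ldots,\psi_{y_i-1}$ whose last place is at most $t_i$. These spaces increase with $i$ and have dimension at most $n$. So $\mathcal U_{i-2}=\mathcal U_i$ for some $i\ge3$. Write $\mathcal U,x,y$ for $\mathcal U_i,x_i,y_i$. For $x\le j<y$ and $j<j'<y$ we have
\begin{equation}\label{three}
p_j\Lambda\in\mathcal U,\qquad \mathcal U\,\psi_{j+1}\Gamma\cdots\Gamma\psi_{j'}\Lambda\subseteq\mathcal U,\qquad \mathcal U\,q_{j+1}=0.
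\end{equation}
The first statement holds by definition. For the other two take a spanning vector $p\Lambda$ of $\mathcal U_{i-2}$. By (\ref{jump}), $p\Lambda\psi_{j+1}=p\Gamma\psi_{j+1}$, so both expressions come from subsequences. In the last case the subsequence omits the index $y_{i-2}$, so its value is $0$.

The value of the whole sequence is $p_x\Gamma\psi_{x+1}\Gamma\cdots\psi_{y-1}\Gamma q_y$. If $y=x+1$, it is zero by (\ref{jump}) and (\ref{three}). Otherwise replace each of the displayed factors $\Gamma$ by $\Gamma-\Lambda$, which is the corresponding factor for the interval $J=[t_{i-1},t_i-1]$. Since $k_x\le t_{i-1}<k_{x+1}$ and $k_{y-1}<t_i\le k_y$, the two outer factors $1-\Pi$ may be replaced by $\pi_{t_{i-1}}-\Pi$ and $\pi_{t_i-1}-\Pi$. So the new expression contains a $J$-value as a factor. It vanishes by Lemma \ref{values}, because $J\subseteq[a+1,b-1]$ is $N$-exact.

On the other hand, when the new expression is expanded, every term containing a factor $\Lambda$ vanishes by (\ref{three}). The remaining term is the original value. Hence that value is zero, a contradiction. \qed

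\bigskip

We now show, by downward induction on $\rho$, that there is $N$ depending only on $W$ and $\rho$ such that all intervals with $r(I)>\rho$ are $N$-exact. For $\rho=W$ there are no such intervals. Suppose that $N$ works for $\rho$, and let $I=[a,b]$ have $r(I)=\rho$.

Assume first that $b-a\le1$ or $r([a+1,b-1])>\rho$. Then all subintervals of $[a+1,b-1]$ are $N$-exact. By the two lemmas, either $I$ is $N$-exact, or $r_N(I)$ increases when $N$ is multiplied by $(c(NW)+1)!$. After $W$ such multiplications we reach a number $N'$ for which all these intervals are $N'$-exact.

For the remaining intervals we use induction on $b-a$. Here $r$ takes the value $\rho$ on $[a,b-1]$, $[a+1,b]$ and $[a+1,b-1]$, so these three are $N'$-exact. The Frobenius inequality $\rk ABC\ge\rk AB+\rk BC-\rk B$ gives $r_{N'}(I)\ge\rho$. This completes both inductions.

Finally, let $f$ be a homogeneous non-commutative polynomial of degree $d\ge1$. Its $k$-th {\it coefficient matrix} has rows and columns indexed by the monomials of degrees $k$ and $d-k$, and its entries are the coefficients of their products. The {\it width} of $f$ is the largest rank of these matrices. Regard the rows of the $k$-th matrix as polynomials of degree $d-k$, and choose a basis of their span. The basis for $k-1$ is obtained from the basis for $k$ by left multiplication by a matrix $L_k$ of linear forms. So $f=L_1\cdots L_d$, with sizes bounded by the width \cite{nisan}. Taking $\rho=0$ above, we obtain the following.

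\begin{proposition}\label{width}
For every $W$ there is $N=N(W)$ such that no non-zero homogeneous non-commutative polynomial over $\C$ of width at most $W$ vanishes identically on $N\times N$ complex matrices. \qed
\end{proposition}

\section{On the even Artin groups with two generators}

Let $H=\<s,t\mid (st)^k=(ts)^k\>$ with $2\le k\le\infty$; for $k=\infty$ there is no relation. A {\it word} is a product of non-trivial powers of generators, called its {\it syllables}. We write $|h|$ for the number of syllables of a word $h$, and call $h$ {\it shortest} if no word with fewer syllables represents the same element.

We use an affine form of the two-parameter reflection representation of the Hecke algebra \cite{cik}. The Burau representation in rank two is faithful \cite{lx}, but we need more: individual coordinates must not vanish.

Fix $u\in\C$ with $|u|=1$, not a root of unity, and an indeterminate $v$. Put $\gamma=2\cos(\pi/k)$, so that $\gamma=2$ for $k=\infty$, and
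$$C=\frac uv+\frac vu+\gamma,\qquad D=uv+\frac1{uv}-\gamma,\qquad \kappa_n(v)=\frac{1-(-v^2)^n}{v+v^{-1}}.$$
For $n\ne0$, $\kappa_n$ is a Laurent polynomial and $\kappa_n(u)\neq0$. A {\it state} is a triple $(x,y,b)$ with $x,y\in\C[v^{\pm1}]$ and $b\in\C$. We let
\begin{equation}\label{action}
\begin{aligned}
(x,y,b)\,s^n&=\bigl((-u^2)^nx+\kappa_n(u)(Cy+b),\ y,\ b\bigr),\\
(x,y,b)\,t^n&=\bigl(x,\ (-v^2)^ny+\kappa_n(v)x,\ b\bigr).
\end{aligned}
\end{equation}
A state is determined by $b$ and the vector $\zeta=D\,(x,Cy)-b\,(v+v^{-1},C)$. The generators $s$ and $t$ multiply $\zeta$ by
$$\sigma=\begin{pmatrix}-u^2&0\\ u&1\end{pmatrix}\quad\mbox{and}\quad\tau=\begin{pmatrix}1&vC\\0&-v^2\end{pmatrix}.$$
The matrix $R=(uv)^{-1}\sigma\tau$ has trace $\gamma$ and determinant $1$. Hence $R^i=[i]R-[i-1]$ for all $i\in\Z$, where $[i]=\sin(i\pi/k)/\sin(\pi/k)$, or $[i]=i$ if $k=\infty$. For finite $k$ we get $R^k=-1$. So (\ref{action}) is an action of $H$, and the central element $z=(st)^k$ multiplies $\zeta$ by $-(uv)^k$. For $k=\infty$, powers of $z$ are to be omitted below. For $p,q\in\C$,
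\begin{equation}\label{ends}
(p,q)R=-vp\,(0,1)+(\mbox{a constant vector})+v^{-1}(q-up)\,(1,u).
\end{equation}

Call a state {\it initial} if it is non-zero and of the form $(x,0,b)$ with $x\in\C$. Call it {\it resting} if moreover $x=0$. The initial states are permuted by $s$, and the resting ones are fixed by $t$. For an initial state $\xi$ there is at most one $a$ such that $\xi s^a$ is resting. Put $H_\xi=s^a\<t\>s^{-a}$ if there is such an $a$, and $H_\xi=1$ otherwise. This subgroup fixes $\xi$.

\begin{lemma}\label{cosets}
Let $\xi$ be an initial state, $h\in H$ and $\xi h=(x',y',b)$.
\begin{enumerate}
\item If $y'=0$, and either $b\ne0$ or $x'\in\C$, then $h\in H_\xi\<s\>$.
\item If $x'\in\C$, then $h\in H_\xi\<s\>\<t\>$.
\end{enumerate}
\end{lemma}

\pr (1) Write an element of the coset $H_\xi h$ as
$$z^ns^{a_0}(st)^{i_1}s^{a_1}\cdots(st)^{i_r}s^{a_r},$$
with $r$ as small as possible over the whole coset. Then $[i_1],\ldots,[i_r]$ and $a_1,\ldots,a_{r-1}$ are non-zero. Suppose that $r\ge1$, and put $\xi_1=\xi s^{a_0}=(x,0,b)$.

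If $\xi_1s$ is resting, we may delete the first letter $t$ without leaving the coset. This replaces $(a_0,i_1)$ by $(a_0+1,i_1-1)$. So we may assume that $\xi_1s$ is not resting, that is, $ux\ne b$.

The vector $\zeta_1$ of $\xi_1$ has coefficient $(ux-b,-b/u)$ at $v$ and coefficient $(x/u-b,-bu)$ at $v^{-1}$. By (\ref{ends}), the coefficients of $\zeta_1R^{i_1}$ at $v^2$ and $v^{-2}$ are
$$-[i_1](ux-b)\,(0,1)\quad\mbox{and}\quad-[i_1]\,x\,(1,u).$$
The first is non-zero, and so is the second if $x\ne0$.

If $x=0$, we may insert a letter $t$ after $s^{a_0}$. Since $t(st)^{i_1}=s^{-1}(st)^{i_1+1}$, minimality gives $[i_1+1]\ne0$. Also $\zeta_1R^{i_1}=uv\,\zeta_1\sigma^{-1}R^{i_1+1}$, and $\xi_1s^{-1}$ is not resting. So the lowest term of $\zeta_1R^{i_1}$ has degree $-1$ and is again a multiple of $(1,u)$.

In both cases the highest coefficient of $\zeta_1R^{i_1}$ is a multiple of $(0,1)$, the lowest is a multiple of $(1,u)$, and their degrees differ by at least $3$. Each further factor $\sigma^aR^i$ preserves this description. Indeed, $p=\kappa_a(u)$ for $(p,q)=(0,1)\sigma^a$, and $q-up=\kappa_a(u)$ for $(p,q)=(1,u)\sigma^a$, so (\ref{ends}) applies. The last factor $\sigma^{a_r}$ does not change the second coordinate.

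So the second coordinate of the vector of $\xi h$ has two non-zero terms whose degrees differ by at least $3$. But this coordinate is $-bC$, since $y'=0$. This contradiction shows that $r=0$. If $b\ne0$, the second coordinate gives $(-(uv)^k)^nbC=bC$, so $n=0$. If $b=0$, then $x'$ is a non-zero multiple of $v^{kn}$, and again $n=0$.

(2) At a root of $C$ the first coordinate of a state is changed only by $s$, and independently of $y$. Since $x'$ is constant, it follows that $(x',0,b)=\xi s^a$, where $a$ is the exponent sum of $s$ in $h$. Put $\delta=u+u^{-1}$ and $\delta'=v+v^{-1}$. For $|v|=1$ the numbers $\delta,\delta',C$ are real, and we consider
$$\mathcal H(x,y,b)=\delta|x|^2-2\,{\rm Re}\,\bar x(Cy+b)+C\delta'|y|^2.$$
The generator $s$ multiplies $\delta x-Cy-b$ by $-u^2$, and $t$ multiplies $x-\delta'y$ by $-v^2$. Completing squares shows that $\mathcal H$ is invariant. Hence $\mathcal H(x',y',b)=\mathcal H(x',0,b)$, which says that $|x'-\delta'y'|=|x'|$ on the unit circle.

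A Laurent polynomial of constant modulus on the circle is a multiple of a power of $v$. Evaluating at the roots of $\delta'$, we get $x'-\delta'y'=(-v^2)^nx'$ for some $n$. Then $\xi ht^{-n}=(x',0,b)$, and (1) applies. \qed

\bigskip

Call a word of four syllables which begins with a power of $t$ {\it exceptional} if it equals in $H$ a word of four syllables which begins with a power of $s$. An example is $tsts$ when $k=2$.

\begin{proposition}\label{dihedral}
Let $h$ be a shortest word beginning with a power of $t$. Let $\xi=(x,0,b)$ be an initial state with $x\neq0$, and put $\xi h=(x',y',b)$.
\begin{enumerate}
\item If $h$ ends with a power of $t$, and either $|h|=1$ or $b\ne0$, then $y'\neq0$.
\item If $h$ ends with a power of $s$, then $x'\neq0$. If moreover $h$ is not exceptional, then $x'$ is not constant.
\end{enumerate}
\end{proposition}

\pr For $h=t^n$ we have $y'=\kappa_n(v)x\ne0$. For $h=t^ns^m$ we have
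$$x'=(-u^2)^mx+\kappa_m(u)\bigl(C\kappa_n(v)x+b\bigr),$$
which is not constant. So let $|h|\ge3$.

(1) If $y'=0$, Lemma \ref{cosets} gives $h=s^at^ns^m$ in $H$. As $h$ is shortest, $|h|=3$ and $a,n,m\ne0$. By the formula above, $s^at^ns^m$ takes $(0,0,1)$ to a state with non-constant first coordinate. A word of the form $t^{n_1}s^{n_2}t^{n_3}$ does not, a contradiction.

(2) Here $|h|\ge4$. If $x'$ is constant, Lemma \ref{cosets} gives $h=s^at^ns^mt^{n'}$ in $H$, with $\xi s^a$ resting and all four exponents non-zero. So $h$ is exceptional, $b\ne0$, and $x'=\kappa_m(u)b\neq0$. \qed

\bigskip

We shall use only three values of $v$. Let $v_1,v_2,v_3\in\C$ be algebraically independent over $K_0=\Q(\gamma,u)$.

\begin{lemma}\label{points}
Let $(x',y',b)$ be the image of an initial state under an element of $H$, and let $f$ be one of $x'$, $y'$, $Cy'$. If $f\neq0$, then $f$ vanishes at no more than one of $v_1,v_2,v_3$. If $f$ is not constant, then it takes equal values on no more than one of the three pairs of these points.
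\end{lemma}

\pr If $f_1,\ldots,f_r\in K_0[v^{\pm1}]$ are linearly independent and $r\le 3$, the determinant of their values at any $r$ of the points is non-zero. So a non-zero complex combination of them vanishes at fewer than $r$ of the points. By (\ref{action}), $f$ is a complex combination of two elements of $K_0[v^{\pm1}]$, and $f-f(v_1)$ is a combination of three. \qed

\section{Linearity of even Artin groups}

Let $A$ be an even Artin group with generating set $S$. An {\it edge} is a pair $e=\{s,t\}$ with $m_{st}>2$. We apply the previous section to it with $k=m_{st}/2$.

The representation below has the shape of the Burau representation of an Artin group (see \cite{bq}), with matrices in place of its scalar coefficients. For Coxeter groups, representations assembled in this way from rank two pieces are related to free products of algebras in \cite{dpwx}.

A {\it type} is a pair $(s,j)$ with $s\in S$ and $j\in\{1,2,3\}$. Choose algebraically independent complex numbers $u_{sj}$ of modulus $1$, one for each type. Let $u_s$ denote the operator which multiplies vectors of type $(s,j)$ by $u_{sj}$.

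For an edge $e=\{s,t\}$ let $P_e$ be the $18$-dimensional space with basis $f_{sj,tj'}$, $f_{tj',sj}$, where $j,j'\in\{1,2,3\}$. The first index of a basis vector is its type. Let $c=c_{sj,tj'}=c_{tj',sj}$ be a square root of the value of $C$ at $u=u_{sj}$, $v=u_{tj'}$. Let $a^0_{st}$ send $f_{sj,tj'}$ to $c\,f_{tj',sj}$ and kill the vectors $f_{tj',sj}$. Define $a^0_{ts}$ symmetrically.

A {\it marker} on $e$ is a pair $\ell=(\theta_\ell,\eta_\ell)$ consisting of a vector and a linear form (a column) on $P_e$. The vector is $\theta_\ell=\sum_{j'}f_{sj,tj'}$, where $s$ is either end of $e$ and $t$ is the other; we call $(s,j)$ the {\it entry type}. The form $\eta_\ell$ is one of the following:
\begin{itemize}
\item the coordinate of some $f_{tj',sj}$, in which case the {\it exit type} is $(t,j')$;
\item the difference of the coordinates of $f_{sj,tj'}$ and $f_{sj,tj''}$ with $j'<j''$, in which case the exit type is $(s,j)$.
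\end{itemize}
There are $36$ markers on each edge, and $\theta_\ell\eta_\ell=0$. Choose a column $\theta^*_\ell$ of the entry type and a row $\eta^*_\ell$ of the exit type with $\theta_\ell\theta_\ell^*=\eta^*_\ell\eta_\ell=1$ and $\eta_\ell^*\theta_\ell^*=0$. Then $\theta_\ell^*\theta_\ell$ and $\eta_\ell\eta_\ell^*$ are orthogonal idempotents which preserve types.

Let $U_s$ be the direct sum of three copies of $\C^{108}$, of types $(s,1)$, $(s,2)$, $(s,3)$. For each edge $e=\{s,t\}$, identify $U_s\oplus U_t$ with a direct sum of copies of $P_e$, one for each marker on $e$, preserving types. We regard $\theta_\ell^*$ and $\eta_\ell^*$ as belonging to the copy of $\ell$.

Call a sequence of markers {\it admissible} if consecutive markers lie on different edges and the exit type of each is the entry type of the next. The identifications for different edges are independent, so we can choose them with
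\begin{equation}\label{turn}
\eta_\ell^*\theta_{\ell'}^*\neq0\quad\mbox{whenever $\ell,\ell'$ is admissible.}
\end{equation}

Put $W=36\bigl(18|S|^2\bigr)^2$, and take $N=N(W)$ from Proposition \ref{width}. We now bring in the free letters. Take a number $\lambda$ and an $N\times N$ matrix $Y_\ell$ for each marker, such that $\lambda$ and all the matrix entries are algebraically independent over the field generated by the data chosen so far. Put $V_s=U_s\otimes\C^N$ and $V=\bigoplus_sV_s$. Let $\Omega_e$ be the automorphism of $V_s\oplus V_t$ which acts on the copy of $\ell$ as
$$\lambda^{-1}\theta_\ell^*\theta_\ell\otimes1+\lambda\,\eta_\ell\eta_\ell^*\otimes Y_\ell+(1-\theta_\ell^*\theta_\ell-\eta_\ell\eta_\ell^*)\otimes1.$$
It commutes with $u_s$ and $u_t$. For $\xi\in{\rm End}(P_e)$, let $[\xi]_e$ be the conjugate $\Omega_e^{-1}\xi\,\Omega_e$ of the operator acting as $\xi$ on every copy. The map $\xi\mapsto[\xi]_e$ is an algebra homomorphism, and
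\begin{equation}\label{lead}
[\xi]_e=\lambda^2\sum_{\ell\ {\rm on}\ e}(\theta_\ell\,\xi\,\eta_\ell)\ \theta_\ell^*\eta_\ell^*\otimes Y_\ell+\mbox{terms of lower degree in $\lambda$}.
\end{equation}

Put $a_{st}=[a^0_{st}]_e$ if $e=\{s,t\}$ is an edge, and $a_{st}=0$ otherwise. Let $s^n$ act on $(x,b)\in V\oplus V$ by changing only the component $x_s$:
\begin{equation}\label{global}
x_s\longmapsto x_s(-u_s^2)^n+\Bigl(b_s+\sum_{t\ne s}x_ta_{ts}\Bigr)\kappa_n(u_s).
\end{equation}

This defines a linear representation of $A$. The relations with $m_{st}=2$ are clear. For an edge $e=\{s,t\}$, fix $b$ and all components of $x$ other than $x_s,x_t$. After conjugation by $\Omega_e$, the action of $s$ and $t$ is a direct sum of affine actions on planes. On each plane the linear parts are conjugate to values of $\sigma$ and $\tau$, as $c\ne0$. There is a common fixed point, since the equations for it have determinant $(u+u^{-1})(v+v^{-1})-C=D\ne0$. So the relation holds.

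For $g\in A$ define $M(g)\in{\rm End}(V)$ by $(0,b)g=(bM(g),b)$.

\begin{theorem}\label{nonzero}
If $g\neq1$, then $M(g)\neq0$.
\end{theorem}

The proof takes four steps. We compute the leading coefficient of $M(g)$ in $\lambda$, bound its width, choose a good word for $g$, and show that the coefficient is non-zero.

\bigskip

\noindent{\it The leading coefficient.} Let $w=s_1^{n_1}\cdots s_L^{n_L}$ be a shortest word for $g$. We refer to syllables by their positions, and call $s_p$ the {\it letter} of $p$. Two syllables are {\it linked} if their letters form an edge. Between two syllables with the same letter there is a syllable linked to them, since otherwise they could be merged.

A {\it chain} is a sequence $p_0<\cdots<p_r$ in which consecutive terms are linked. By (\ref{global}), $M(g)$ is the sum over all chains of the {\it weights}
$$\Delta_0\,a_{s_{p_0}s_{p_1}}\,\Delta_1\,a_{s_{p_1}s_{p_2}}\cdots\Delta_r.$$
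Here, with $s=s_{p_i}$, the factor $\Delta_i$ is $\kappa_{n_{p_i}}(u_s)$ times the product of the $(-u_s^2)^{n_p}$ over the syllables $p$ with letter $s$ and $p_i<p<p_{i+1}$, where $p_{r+1}=L+1$.

Divide the steps of a chain into {\it runs}, the maximal sequences of consecutive steps along one edge. The {\it length} of the chain is the number of its runs. Its {\it route} is $(z_0,e_1,z_1,\ldots,e_d,z_d)$, where the $i$-th run goes along $e_i$ from the letter $z_{i-1}$ to the letter $z_i$. Chains, weights and routes are unaffected by exchanging adjacent commuting syllables.

Let $d$ be the largest length of a chain in $w$. If $d=0$, the letters of $w$ are distinct and $M(g)$ is the direct sum of the operators $\kappa_{n_p}(u_{s_p})$ and a zero block. So we assume that $d\ge1$.

The weight of a chain with runs along $e_1,\ldots,e_i$ has the form $[\xi^1]_{e_1}\cdots[\xi^i]_{e_i}$. Here $\xi^r$ is the product of the factors of the $r$-th run, with $a^0$ in place of $a$. A factor $\Delta$ between two runs may be assigned to either. By (\ref{lead}), $M(g)$ has degree at most $2d$ in $\lambda$. The coefficient of $\lambda^{2d}$ is the value at the matrices $Y_\ell$ of the non-commutative polynomial
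\begin{equation}\label{top}
F=\sum_{\ell_1,\ldots,\ell_d\ {\rm admissible}}X_d(L)\ \theta^*_{\ell_1}\eta^*_{\ell_1}\cdots\theta^*_{\ell_d}\eta^*_{\ell_d}\otimes Y_{\ell_1}\cdots Y_{\ell_d}.
\end{equation}
The scalars $X_d(L)$ depend on the markers, and are defined as follows. Let $\ell_i$ lie on $e_i$. For $1\le i\le d$ put
$${\bf v}_i(p)=\sum(\theta_{\ell_1}\xi^1\eta_{\ell_1})\cdots(\theta_{\ell_{i-1}}\xi^{i-1}\eta_{\ell_{i-1}})\,\theta_{\ell_i}\xi^i\in P_{e_i},\qquad X_i(p)={\bf v}_i(p)\eta_{\ell_i}.$$
The sum is over the chains with runs along $e_1,\ldots,e_i$ in the word formed by the first $p$ syllables of $w$. Let $X_0(p)={\bf v}_0(p)$ be the scalar by which the sum of the weights of the one-term chains of that word acts on the entry type of $\ell_1$. Only chains which follow the route $(z_0,e_1,z_1,\ldots)$ given by the entry and exit letters of the markers contribute to the $X_i$.

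These quantities obey a simple recursion in $p$. The number $X_i$ changes only at syllables $z_i^n$, and there
$$X_i\longmapsto(-u^2)^nX_i+\kappa_n(u)B_i,$$
where $u$ belongs to the exit type of $\ell_i$ (the entry type of $\ell_1$ if $i=0$), $B_0=1$, and the other $B_i$ are given in (\ref{exit}) below. Assume this for $i-1$. Let $(s,j)$ be the entry type of $\ell_i$, let $e_i=\{s,t\}$, and write
$${\bf v}_i+X_{i-1}\theta_{\ell_i}=\sum_{j'}\bigl(x^{j'}f_{sj,tj'}+c\,y^{j'}f_{tj',sj}\bigr).$$
Sort the chains according to whether they use the new syllable. This shows that syllables $s^n$ and $t^n$ change $(x^{j'},y^{j'})$ by the formulas (\ref{action}), with $u=u_{sj}$, $v=u_{tj'}$ and $b$ the current value of $B_{i-1}$. Other syllables do not change it. As $\theta_{\ell_i}\eta_{\ell_i}=0$, the recursion holds for $i$ with
\begin{equation}\label{exit}
(X_i,B_i)=\begin{cases}\bigl(c\,y^{j'},\ c\,x^{j'}\bigr)&\mbox{if } z_i=t,\\
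\bigl(x^{j'}-x^{j''},\ (Cy)^{j'}-(Cy)^{j''}\bigr)&\mbox{if } z_i=s,\end{cases}
\end{equation}
where $j'$ and $j''$ are the indices in $\eta_{\ell_i}$. Note that $B_i$ changes only at syllables whose letter is the end of $e_i$ other than $z_i$.

\begin{lemma}\label{bounded}
Every entry of $F$ has width at most $W$.
\end{lemma}

\pr Let $\phi(p)$ be the largest length of a chain ending at $p$. It does not decrease along chains, and syllables with the same letter are joined by a chain. So after exchanging commuting syllables we may assume that $\phi$ is non-decreasing.

In a chain of length $d$, a syllable $p$ reached by a step of the $i$-th run satisfies $i\le\phi(p)\le i+1$. For the upper bound, replace the part of the chain up to $p$ by a chain of length $\phi(p)$; the result has length at least $\phi(p)+d-i-1$. In the same way the first term has $\phi\le1$.

Fix $k$ with $1\le k<d$, and let $p$ be the last syllable with $\phi(p)\le k$. The part in $[1,p]$ of a chain of length $d$ is then non-empty and has $k-1$ or $k$ runs. So $X_d(L)$ is a linear function of $({\bf v}_{k-1}(p),{\bf v}_k(p))$. The coefficients of this function depend only on $\ell_{k-1},\ldots,\ell_d$, and its argument depends only on $\ell_1,\ldots,\ell_k$.

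Once $\ell_k$ is fixed, an entry of the matrix factor in (\ref{top}), taken to be $0$ for inadmissible sequences, is a function of $\ell_1,\ldots,\ell_k$ times a function of $\ell_{k+1},\ldots,\ell_d$. So the rows of the $k$-th coefficient matrix with given $\ell_{k-1}$ and $\ell_k$ span a space of dimension at most $36$. There are at most $18|S|^2$ markers, which gives the bound. \qed

\bigskip

\noindent{\it The choice of a word.} Let $(z_0,e_1,\ldots,e_d,z_d)$ be the route of a chain of length $d$. We trace it through $w$ as early as possible. Let $\alpha_0$ be the first syllable with letter $z_0$. For $i\ge1$ write $e_i=\{s,t\}$ with $s=z_{i-1}$, and let $\nu_i$ be the first $t$-syllable after $\alpha_{i-1}$. Put $\alpha_i=\nu_i$ if $z_i=t$; otherwise let $\alpha_i$ be the first $s$-syllable after $\nu_i$. By induction these syllables exist, and no chain following the route completes its $i$-th run before $\alpha_i$.

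Let $\omega_i$ be the last $z_i$-syllable before $\nu_{i+1}$, where $\nu_{d+1}=L+1$. Let $h_0$ consist of the $z_0$-syllables before $\nu_1$. For $i\geq1$ let $h_i$ be the word formed by the syllables in $[\nu_i,\omega_i]$ with letters in $e_i$. All of these are unaffected by exchanging adjacent commuting syllables.

Among all shortest words for $g$, and all routes of longest chains in them, we now choose a word and a route for which $(d,|h_0|,|h_1|,\ldots,|h_d|)$ is lexicographically largest.

Let $\mu_i$ be the next $z_i$-syllable after $\omega_i$, if there is one. Call $i<d$ {\it loose} if $\mu_i$ exists and some chain starting at $\mu_i$ has the route $(z_i,e_{i+1},\ldots,z_d)$. If $i\ge1$ is loose, let $h_i^+$ be formed by the syllables in $[\nu_i,\mu_i)$ with letters in $e_i$. Otherwise put $h_i^+=h_i$.

\begin{lemma}\label{blocks}
We have $|h_0|=1$. For $1\le i\le d$, with $e_i=\{s,t\}$ and $s=z_{i-1}$, the following hold.
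\begin{enumerate}
\item A chain which begins and ends in $h_i^+$ lies entirely in $h_i^+$.
\item The word $h_i^+$ is a shortest word in $s,t$, beginning with a power of $t$.
\item If $|h_i^+|\ge3$, then $i-1$ is loose.
\item If $z_i=s$, then $h_i$ is not exceptional.
\end{enumerate}
\end{lemma}

\pr Suppose that $h_0$ has two syllables. Between them there is a linked syllable, and its letter is not in $e_1$, by the definition of $\nu_1$. Passing through these three syllables and then following the route from $\nu_1$ gives a chain of length $d+1$. So $|h_0|=1$.

(1) If not, there is a chain $K$ from $p\in h_i^+$ to $p'\in h_i^+$ which has interior terms, all with letters outside $e_i$. None of its runs is along $e_i$. Follow the route up to $\alpha_{i-1}$, go on to $p$ by a run along $e_i$, and then follow $K$. This gives a chain of length at least $i+1$.

If the letter of $p'$ is not $z_i$, step to $\mu_i$ if $i$ is loose and to $\omega_i$ otherwise, and follow the rest of the route. The resulting chain has length greater than $d$.

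If the letter of $p'$ is $z_i$, then $p'\le\omega_i$ and we follow the rest of the route directly from $p'$. The length again exceeds $d$, unless $i<d$ and $K$ is a single run along $e_{i+1}$. In that case $p$ also has the letter $z_i$, so $\alpha_i\le p<p'\le\omega_i$. Then the other letter of $e_{i+1}$ occurs between $\alpha_i$ and $\omega_i$, contrary to the definition of $\nu_{i+1}$.

(2) Reorder $w$ as follows. First come the syllables outside $h_i^+$ which cannot be reached from it by a chain, then $h_i^+$, and then the rest. By (1), no two linked syllables change their order, and hence neither do two syllables with the same letter. So $h_i^+$ is a subword of a shortest word for $g$.

(3) The second syllable of $h_i^+$ is $\mu_{i-1}$. Step from it to the third. If $z_i=t$, the third syllable is at most $\omega_i$, and we can follow the rest of the route. If $z_i=s$, we first step to the next $s$-syllable. This is either at most $\omega_i$, or it is $\mu_i$ and $i$ is loose.

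(4) Reorder $w$ as in (2). If $h_i$ is exceptional, replace it by an equal word $s^at^ns^mt^{n'}$. The new word is again shortest. It contains a chain with the same route, whose $i$-th run passes through $t^n$ and $s^m$. The words $h_0,\ldots,h_{i-2}$ are unchanged, while $h_{i-1}$ gains the syllable $s^a$. This contradicts our choice. \qed

\bigskip

\noindent{\it Proof of Theorem \ref{nonzero}.\quad} We choose markers $\ell_1,\ldots,\ell_d$ along the chosen route, one at a time, such that
\begin{equation}\label{invariant}
X_i(\omega_i)\neq0,\qquad\mbox{and}\qquad B_i(\mu_i)\ne0\ \mbox{ if $i$ is loose.}
\end{equation}
Let the first entry type be $(z_0,1)$. Then (\ref{invariant}) holds for $i=0$, because $|h_0|=1$ and $B_0=1$.

Suppose that (\ref{invariant}) holds for $i-1$. Let $(s,j)$ be the type reached so far, and let $e_i=\{s,t\}$. No chain contributes to ${\bf v}_i$ before $\nu_i$. So just before $\nu_i$ we have $(x^{j'},y^{j'})=(x,0)$ for every $j'$, where $x=X_{i-1}(\omega_{i-1})\ne0$.

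By Lemma \ref{blocks}(1), no syllable linked to $s$ and with letter other than $t$ lies between two $s$-syllables of $h_i^+$. So $B_{i-1}$ has the same value $b=B_{i-1}(\mu_{i-1})$ at all of them; if there are none, put $b=1$. By Lemma \ref{blocks}(3) and (\ref{invariant}), $b\ne0$ whenever $|h_i^+|\ge3$.

Consequently, along $h_i^+$, the pairs $(x^{j'},y^{j'})$ are the values at $v=u_{tj'}$ of the images of the single initial state $\xi=(x,0,b)$. Write
$$\xi h_i=(x',y',b),\qquad \xi h_i^+=(x^+,y^+,b).$$
All non-empty initial subwords of $h_i^+$ are shortest and begin with a power of $t$, so Proposition \ref{dihedral} applies to them.

Suppose that $z_i=t$. Then $y'\ne0$ by part (1) of that proposition. Also $x^+\ne0$, by part (2) applied to the longest initial subword of $h_i^+$ ending with a power of $s$; if there is none, then $x^+=x$. By Lemma \ref{points} there is $j'$ such that neither $y'$ nor $x^+$ vanishes at $u_{tj'}$. Take the marker with this exit.

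Suppose that $z_i=s$. Then $x'$ is not constant, by part (2) and Lemma \ref{blocks}(4). Also $y^+\ne0$, by part (1) applied to the longest initial subword of $h_i^+$ ending with a power of $t$. Hence $Cy^+$ is not constant. By Lemma \ref{points} there is a pair $j'<j''$ such that both $x'$ and $Cy^+$ take different values at $u_{tj'}$ and $u_{tj''}$. Take the marker given by this pair.

In both cases (\ref{exit}) gives (\ref{invariant}) for $i$. At the end we have $X_d(L)=X_d(\omega_d)\ne0$. By (\ref{turn}) and (\ref{top}), some entry of $F$ is a non-zero polynomial. By Lemma \ref{bounded} and Proposition \ref{width}, it does not vanish identically on $N\times N$ matrices. So it does not vanish at the generic matrices $Y_\ell$. Since $\lambda$ is transcendental over the field generated by all the other data, $M(g)\ne0$. \qed

\begin{corollary}\label{main}
Every even Artin group on $n$ generators embeds in ${\rm GL}_{m}(\C)$, where $m$ depends only on $n$.
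\end{corollary}

\pr By Theorem \ref{nonzero}, the representation (\ref{global}) is faithful. Its degree is $648\,n\,N(W)$, with $W=36(18n^2)^2$. \qed

\section{Some further remarks}

The standard theorems on finitely generated linear groups in characteristic zero now apply to all even Artin groups.

\begin{corollary}
Let $A$ be a finitely generated even Artin group.
\begin{enumerate}
\item $A$ is residually finite and Hopfian.
\item For all but finitely many primes $p$, the group $A$ has a residually $p$-finite subgroup of finite index.
\item Every subgroup of $A$ is virtually soluble or contains a free group of rank two.
\item The word problem of $A$ is solvable in logarithmic space.
\item The subgroup generated by any subset $T$ of the standard generators is closed in the profinite topology.
\end{enumerate}
\end{corollary}

\pr Statements (1) and (2) are the theorems of Mal'cev and Platonov (see \cite[Chapter 4]{wehrfritz}). Statement (3) is the Tits alternative \cite{tits}, and (4) is the theorem of Lipton and Zalcstein \cite{lz}. For (5), since the labels are even, killing the generators outside $T$ defines a retraction of $A$ onto $\<T\>$. A retract of a residually finite group is closed. \qed

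\begin{remar}
{\rm Evenness was used to give the two ends of an edge independent eigenvalues $-u^2$ and $-v^2$. When $m_{st}$ is odd, $s$ and $t$ are conjugate, and no such two-dimensional family exists. An extension to odd labels would need a substitute for Proposition \ref{dihedral}.}
\end{remar}

\begin{remar}
{\rm The proof uses transcendental numbers throughout, so it does not give linearity over $\Z$, which is the conclusion in \cite{mrv}. The degree comes from Ramsey's theorem and is very large, and we have made no attempt to reduce it.}
\end{remar}

\end{document}
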